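\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumerate}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}(2,\C)}
\newcommand{\B}{\mathcal{B}}
\newcommand{\QF}{\mathcal{QF}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\begin{document}

\title{The Bowditch set of the four-holed sphere and Bowditch's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the domain of discontinuity found by Maloni, Palesi and Tan in a relative $\SL$ character variety of the four-holed sphere is the largest possible one, and that it is empty only for the Cayley cubic. For type-preserving characters we identify it with quasi-Fuchsian space, proving Bowditch's conjecture, and we show that the mapping class group acts ergodically on its complement.
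\end{abstract}

\maketitle

\section{Introduction}

Bowditch \cite{Bow} studied type-preserving representations of the once-punctured torus group into $\SL$ through the traces of simple closed curves. His BQ-conditions ask that none of these traces lie in $[-2,2]$ and that only finitely many have modulus at most $2$. They define an open set containing the quasi-Fuchsian representations, and he conjectured that it contains nothing else \cite[Conjecture A]{Bow}. Tan, Wong and Zhang \cite{TWZ} extended the conditions to arbitrary boundary trace and obtained a domain of discontinuity for the mapping class group. Lee and Xu \cite{LX} and Series \cite{Se} identified this domain with the set of primitive stable characters.

Less is known about the complement. Bowditch showed that it has interior, and Ng and Tan \cite{NT} proved that it contains every type-preserving character with a simple trace of modulus less than $1/2$. They asked whether the action on its interior is ergodic. Rebelo and Roeder \cite{RR1} introduced the Fatou and Julia sets of the action and found a dense orbit in the Julia set. Their problem list \cite{RR2} records Bowditch's conjecture as open.

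\medskip

Let $S$ be the four-holed sphere and $\Gamma$ its mapping class group. The characters of $\pi_1(S)$ with boundary traces $(a,b,c,d)\in\C^4$ form the cubic surface
\begin{equation}\label{eq:cubic}
x^2+y^2+z^2+xyz=px+qy+rz+s,
\end{equation}
where $p=ab+cd$, $q=bc+ad$, $r=ac+bd$ and $s=4-a^2-b^2-c^2-d^2-abcd$. Put $\mu=(p,q,r,s)$. The main theorem of Maloni, Palesi and Tan \cite{MPT} says that suitable BQ-conditions define an open subset $\B_\mu$ of this surface, the \emph{Bowditch set}, on which $\Gamma$ acts properly discontinuously. It does not say whether $\B_\mu$ is non-empty, whether it can be enlarged, or what happens outside it. We settle the first two points for all boundary traces. Measure always refers to the symplectic volume.

\begin{introthm}\label{thmA}
Let $\mu\in\C^4$.
\begin{enumerate}[(i)]
\item Every open invariant set on which $\Gamma$ acts properly discontinuously is contained in $\B_\mu$. The action on the complement of $\B_\mu$ is conservative, that is, it has no wandering set of positive measure.
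\item $\B_\mu$ is non-empty if and only if $\mu\neq(0,0,0,4)$.
\end{enumerate}
\end{introthm}

For the one-holed torus, maximality is asserted in \cite{NT}, with reference to \cite{TWZ}. Part (ii) answers Question 5 of \cite{RR2}. Non-emptiness was known for real $\mu$ with $(p,q,r)\ne0$ \cite{MPT}, and near the parameters $(0,0,0,s)$ with $s\ne4$ \cite{RR1}.

Our main results concern the \emph{type-preserving case}. By this we mean either $S$ with $a=b=c=d=2$, or the once-punctured torus with commutator trace $-2$, which corresponds to $\mu=0$.

\begin{introthm}[Bowditch's conjecture]\label{thmB}
In the type-preserving case, a character satisfies the BQ-conditions if and only if it is quasi-Fuchsian.
\end{introthm}

\begin{introthm}\label{thmC}
In the type-preserving case, the mapping class group acts ergodically on the complement of quasi-Fuchsian space, and the boundary of quasi-Fuchsian space has measure zero.
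\end{introthm}

This answers the question of Ng and Tan, as well as Questions 1 and 2 of \cite{RR2}; see Corollary \ref{cor:fatou}.

Both theorems come from a dichotomy for punctured torus characters with no real simple trace (Theorem \ref{thm:path}). If some simple trace has modulus at most $\sqrt2$, the orbit accumulates at the character $(0,0,0)$. Otherwise there is a path in the Farey tree which has traces with positive imaginary part on one side and traces with negative imaginary part on the other, and all ideal tetrahedra along it are positively oriented. Such layered triangulations go back to J{\o}rgensen \cite{Jo} and Akiyoshi, Sakuma, Wada and Yamashita \cite{AWSY}, and Gu\'eritaud \cite{Gu} proved that they triangulate the convex cores of quasi-Fuchsian groups. The new point is that positivity follows from trace inequalities alone, with no assumption of discreteness.

In \S\ref{s:not} we fix notation and recall the results we use. The dichotomy is proved in \S\ref{s:est}, Theorems \ref{thmA} and \ref{thmB} in \S\ref{s:dom}, and Theorem \ref{thmC} in \S\ref{s:erg}. In \S\ref{s:end} we say what remains open.

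\section{Notation}\label{s:not}

\subsection{$\mu$-Markoff maps}
Let $\Sigma$ be the trivalent tree dual to the Farey triangulation. Its set $\Omega$ of complementary regions is identified with the set of essential simple closed curves. We write $e=(X,Y;W\to Z)$ for the edge with \emph{sides} $X,Y$, directed from the vertex $(X,Y,W)$ to the vertex $(X,Y,Z)$. Taking traces turns a point of \eqref{eq:cubic} into a \emph{$\mu$-Markoff map} $\phi\colon\Omega\to\C$. We denote both the surface and the set of these maps by $\Phi_\mu$, and we write $x=\phi(X)$, $y=\phi(Y)$, and so on.

The group $\Gamma$ acts by the words of even length in the three involutions $x\mapsto p-yz-x$, $y\mapsto q-xz-y$, $z\mapsto r-xy-z$. Thus the orbit of $\phi$ consists of the triples seen at every second vertex of $\Sigma$. The action preserves $\omega=dx\wedge dy/(2z+xy-r)$ and the measure $\vol=\omega\wedge\bar\omega$. The singular points of $\Phi_\mu$ are quotient singularities, so compact sets have finite volume; see \cite[\S2]{RR2}. We call $\phi$ \emph{generic} if it takes no real value. Almost every $\phi$ is generic.

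\subsection{The BQ-conditions}
Let $\Omega_\phi(k)=\{X:|\phi(X)|\le k\}$. The set $\B_\mu$ consists of the maps with no value in $[-2,2]$ for which $\Omega_\phi(L)$ is finite, where $L=L(\mu)$ is the constant of \cite{MPT}. Besides the theorem quoted above, we use two facts from that paper. For every $\phi$ and $k\ge L$, the union of the regions in $\Omega_\phi(k)$ is connected. For $\phi\in\B_\mu$, all the sets $\Omega_\phi(k)$ are finite. When $\mu=0$ one can take $L=2$ \cite{Bow}.

\subsection{The type-preserving case}\label{ss:tp}
When $\mu=0$ we replace $\phi$ by $-\phi$ and speak simply of \emph{Markoff maps}. They satisfy
\[
x^2+y^2+z^2=xyz,\qquad z+w=xy,\qquad zw=x^2+y^2
\]
at each edge $(X,Y;W\to Z)$, and they are the type-preserving characters of the punctured torus. Let $\Phi$ be the set of Markoff maps, $\B$ its Bowditch set, and $\QF\subset\B$ the set of quasi-Fuchsian maps. A \emph{sign change} negates two of the three coordinates; it does not affect the representation into $\mathrm{PSL}(2,\C)$. We use the following known fact (see \cite{Su,Mi}):
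\begin{equation}\label{eq:AH}
\text{the set of discrete faithful characters is closed in $\Phi$, and its interior is $\QF$.}
\end{equation}

For $a=b=c=d=2$ we have $\mu=(8,8,8,-28)$, and $\phi\mapsto2-\phi^2$ is a $\Gamma$-equivariant map from $\Phi$ onto $\Phi_\mu$, namely the quotient by sign changes. The preimage of $\B_\mu$ is $\B$. Corresponding representations are restrictions of one representation of the $(2,2,2,\infty)$ orbifold group to subgroups of finite index \cite[Chapter 2]{AWSY}, so one is quasi-Fuchsian exactly when the other is. It therefore suffices to prove Theorems \ref{thmB} and \ref{thmC} for $\Phi$.

\subsection{Acute paths}
Fix $\phi\in\Phi$. A region $X$ is \emph{small} if $|x|\le2$. The map $\phi$ is \emph{thick} if it is generic and $|\phi|>\sqrt2$ everywhere. A directed edge $(X,Y;W\to Z)$ is \emph{escaping} if $|x|,|y|>2$ and $|z|\ge|w|$.

An edge is \emph{separating} if one side has its value in the open first quadrant and the other in the open fourth quadrant. A vertex is \emph{acute} if the ratio of any two of its values has positive real part. An \emph{acute path} is a path of separating edges all of whose vertices are acute. At an acute endpoint of a separating edge the third value has positive real part. So there is exactly one more separating edge at this vertex, unless the third value is real. Arguments are always taken in $(-\pi,\pi]$.

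\section{Estimates on Markoff maps}\label{s:est}

This section is devoted to the following dichotomy.

\begin{Theorem}\label{thm:path}
Let $\phi\in\Phi$ be generic.
\begin{enumerate}
\item If $\phi$ is not thick, its $\Gamma$-orbit accumulates at $(0,0,0)$.
\item If $\phi$ is thick, then after a sign change it has a bi-infinite acute path. With finitely many exceptions, each edge of this path either has a small side or is escaping when directed away from a fixed base vertex.
\end{enumerate}
\end{Theorem}

Part (1) sharpens the trace reduction arguments of \cite[\S5]{Bow} and \cite{NT}.

\subsection{Neighbors around a region}
From now on $a,b$ no longer denote boundary traces. Let $x\notin[-2,2]$. After a sign change and complex conjugation we can write $x=2\cosh\ell$ with $\ell=a+ib$, $a>0$ and $0\le b\le\pi/2$. The values of the successive neighbors $Y_n$ of $X$ satisfy $y_{n-1}+y_{n+1}=xy_n$. With the vertex relation this gives
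\begin{equation}\label{eq:fan}
y_n=\pm xt_n,\qquad t_n=\frac{\cosh\tau_n}{\sinh\ell},\qquad\tau_n=u_n+iv_n=\tau_0+n\ell,
\end{equation}
with a sign independent of $n$. The $\tau_n$ lie on a line $v=v_*+(b/a)u$, and by adding a multiple of $i\pi$ we arrange that $|v_*|\le\pi/2$. Reversing the order of the neighbors replaces $\tau_n$ by $-\tau_{-n}$. Since $y_{n+1}/y_n\to e^{\pm\ell}$ as $n\to\pm\infty$, the $y_n$ cannot stay in one quadrant if $b>0$. Hence
\begin{equation}\label{eq:leave}
\text{an acute path has only finitely many edges on the boundary of any one region.}
\end{equation}

We shall use the identities
\begin{gather*}
|\cosh(u+iv)|^2=\sinh^2u+\cos^2v=\tfrac12(\cosh2u+\cos2v),\\
|\sinh\ell|^2=\sinh^2a+\sin^2b=\cosh^2a-\cos^2b,\qquad|x|^2=4(\cosh^2a-\sin^2b).
\end{gather*}
If $\lambda,\lambda'$ have non-negative real and imaginary parts and $\Im(\lambda+\lambda')\le\pi/2$, then
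\begin{equation}\label{eq:super}
|\sinh(\lambda+\lambda')|^2\ge|\sinh\lambda|^2+|\sinh\lambda'|^2,
\end{equation}
because $\sinh^2$ and $\sin^2$ are superadditive in this range.

\begin{Lemma}\label{lem:three}
If $\sin^2b\ge1/2$, some neighbor of $X$ satisfies $|y|^2\le|x|^2\cosh a/(2\sin^2b)$.
\end{Lemma}

\begin{proof}
The identities above give
\[
|y_{n-1}|^2+(4\sin^2b-2)|y_n|^2+|y_{n+1}|^2=2|x|^2\cosh2u_n.
\]
The weights are non-negative with sum $4\sin^2b$. Choose $n$ with $|u_n|\le a/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:path}(1)]
If $|x|^2\le2$, then $2\sin^2b=2\cosh^2a-|x|^2/2>(2-|x|^2/2)\cosh a>1$. So $X$ has a neighbor with $|y|^2<2|x|^2/(4-|x|^2)\le|x|^2$. Repeating this gives a sequence of regions, each adjacent to the next, whose values tend to $0$. By the vertex relation, the triples at both ends of their common edges tend to $(0,0,0)$.
\end{proof}

\subsection{Small regions of a thick map}
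Let $\phi$ be thick and $m=\inf|\phi|$. If the infimum is attained, let $X_0$ be a region attaining it. Otherwise $\phi\notin\B$, so there are small regions, and we choose a small $X_0$ with $|x_0|^2<4m^2/3$. In either case $X_0$ is small if any region is. A region is \emph{controlled} if it is small or equal to $X_0$.

\begin{Lemma}\label{lem:fan}
Let $X$ be controlled, with the notation \eqref{eq:fan}.
\begin{enumerate}[(i)]
\item If $b<\pi/2$ and $|v_n|\le\pi/2+b$, then $\Re t_n>0$.
\item If $b<\pi/2$ and both $X$ and $Y_n$ are small, then $|v_n|\le\pi/2+b$.
\item If $X=X_0$, then $b<\pi/2$, and there are $n$ and $n'=n\pm1$ with $|v_n|<\pi/2$, $\Im(xt_n)<0$ and $\Re(t_{n'}/t_n)>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $b>0$ since $\phi$ is generic. First we show that no $\tau_n$ lies in the rectangle
\[
\mathcal R=i\pi/2-[0,a]-i[0,b].
\]
If $\tau_n=i\pi/2-\lambda\in\mathcal R$, then \eqref{eq:super} applied to $\lambda$ and $\ell-\lambda$ gives $|y_n|^2+|y_{n+1}|^2\le|x|^2$. This is impossible, whether $X$ is small or $|x|=m$. By symmetry no $\tau_n$ lies in $-\mathcal R$, and it follows that $|v_*|<\pi/2$. In (i) and (ii) we drop the index $n$ and assume $v\ge0$.

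\smallskip
(i) The sign of $\Re t$ is that of
\[
\cosh u\cos v\sinh a\cos b+\sinh u\sin v\cosh a\sin b.
\]
This is positive if $v<\pi/2$ and $u\ge0$. Suppose $v=\pi/2-\eps<\pi/2$ and $u=-ka<0$, so that $\eps>kb$. We need $\tan\eps/\tan b>\tanh(ka)/\tanh a$. For $k>1$, the left side exceeds $k$ and the right side is less than $k$. For $k\le1$, we have $\eps>b$ because $\tau\notin\mathcal R$, and the inequality again holds. Finally suppose $v=\pi/2+kb$ with $0\le k\le1$. Then $u>ka$, so $\tanh u/\tanh a>k\ge\tan(kb)/\tan b$, as required.

\smallskip
(ii) Let $v=\pi/2+\eps$ with $\eps>b$. We must show that $|y_n|>2$. If $\eps\le\pi/2$, then \eqref{eq:super} applied to $\tau_{n-1}-i\pi/2$ and $\ell$ gives $|y_n|^2\ge|y_{n-1}|^2+|x|^2>4$. So assume $v=\pi+\delta$ with $\delta>0$. Put
\[
\sigma=\sin^2b,\qquad D=|x|^2/4\in(\tfrac12,1],\qquad T=|\tanh\ell|,\quad\text{so that}\quad T^2=1+\frac{2\sigma-1}{D}<3.
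\]
Since $|y_j|=2|\cosh\tau_j|/T$, we have $|\cosh\tau_j|^2>T^2/2$ for all $j$, and our goal is $\sinh^2u+\cos^2\delta>T^2$.

Let $j$ be the last index with $v_j\le\pi/2$. Then $u_j>-a$, and so $u_j>0$ because $\tau_j\notin\mathcal R$. As $n\ge j+2$, we get $u>2a$. If $\sinh^2a\ge1/2$, this gives $\sinh^2u>3>T^2$.

Now assume $\sinh^2a<1/2$. We claim that
\begin{equation}\label{eq:num}
b<1.15,\qquad T^2\le2,\qquad T\ge2\sin(b/2).
\end{equation}
If $\sigma\le1/2$, then $b\le\pi/4$, and $D\ge1-\sigma$ gives $\tan^2b\le T^2\le1$, which suffices. If $\sigma>1/2$, then $T^2\ge2\sigma\ge2(1-\cos b)=4\sin^2(b/2)$. Moreover, Lemma \ref{lem:three} and thickness give $\sigma<D\cosh a$. Since $D=\cosh^2a-\sigma$ and $\cosh a<\sqrt{3/2}$, we obtain
\[
\sigma<\frac{\cosh^3a}{1+\cosh a}<0.83<\sin^2(1.15),\qquad T^2<1+\Big(2-\frac1\sigma\Big)\cosh a<2.
\]
This proves \eqref{eq:num}.

The line through the $\tau_j$ meets $v=\pm\pi/2$ at $u=\pm u_\pm$, where $u_\pm>0$ and $u_++u_-=\pi a/b$. Considering the $\tau_j$ nearest to these two points, we find
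\[
\sinh^2(u_\pm+a/2)+\sin^2(b/2)>T^2/2.
\]
By \eqref{eq:num}, this implies $u_\pm+a/2>h$, where $\sinh h=T/2$. Adding the two inequalities gives $a/b>2h/(\pi+b)$. Therefore
\[
u=\Big(u_++\frac a2\Big)+\Big(\frac\pi2+\delta-\frac b2\Big)\frac ab>2h\,\frac{\pi+\delta}{\pi+b}.
\]
Using the convexity of $\sinh$, then \eqref{eq:num} and the bound $\sin^2\delta\le3\delta/4$, we conclude that
\[
\frac{\sinh^2u+\cos^2\delta}{T^2}>\Big(\frac{\pi+\delta}{4.3}\Big)^2+\frac12-\frac{3\delta}8\ge1.03-0.045\,\delta+0.05\,\delta^2>1.
\]

\smallskip
(iii) Assume $v_*\ge0$, put $c=\cos b$, and take $j$ with $-a<u_j\le0$. Then
\[
2m^2\le|y_j|^2+|y_{j+1}|^2=|x|^2\,\frac{\cosh a\cosh(2u_j+a)+c\cos(2v_j+b)}{\cosh^2a-c^2}\le|x|^2\,\frac{\cosh^2a+c}{\cosh^2a-c^2}.
\]
We claim that
\begin{equation}\label{eq:start}
\sinh^2a<c(1+c).
\end{equation}
If not, the last fraction is at most $1+c$. This is absurd when $|x|=m$. When $X$ is small we have $c(1+c)\le\sinh^2a\le1-c^2$, so $c\le1/2$, contradicting $|x|^2<4m^2/3$. Thus \eqref{eq:start} holds, and in particular $b<\pi/2$.

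We have $xt_n=2\cosh\tau_n/\tanh\ell$, where $\arg\tanh\ell\in(0,\pi/2)$ has tangent $\sin2b/\sinh2a$. Also
\begin{equation}\label{eq:pair}
2\Re\big(\cosh\tau_{n\pm1}\,\overline{\cosh\tau_n}\big)=c\cosh(2u_n\pm a)+\cosh a\cos(2v_n\pm b).
\end{equation}
If $v_j\ge0$, take $n=j$ and $n'=j-1$. Then $\arg\cosh\tau_n\in(-\pi/2,0]$, so $\Im(xt_n)<0$. The expression \eqref{eq:pair} is positive because $|2u_j-a|\ge a$ and $-b\le2v_j-b<\pi-b$.

If $v_j<0$, then $v_{j+1}>0$. Take $\{n,n'\}=\{j,j+1\}$ with $|v_n|\le b/2$. Now \eqref{eq:pair} is positive because $|2v_j+b|<b$. Finally, \eqref{eq:start} gives
\[
|\tan\arg\cosh\tau_n|\le\tanh a\tan(b/2)<\sin2b/\sinh2a,
\]
so again $\Im(xt_n)<0$.
\end{proof}

Let $X$ be controlled with $x$ in the open first quadrant. We call $Y_n$ \emph{central} for $X$ if the sign in \eqref{eq:fan} is $+$ and $|v_n|<\pi/2$. If $x$ is in the fourth quadrant, we apply this definition to $\bar\phi$.

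\begin{Corollary}\label{cor:central}
Let $X$ be controlled and let $X\cap Y$ be a separating edge with an acute endpoint $(X,Y,W)$. Suppose either that $W$ is central for $X$, or that $X$ and one of $Y,W$ are small. Then $Y$ is central for $X$.
\end{Corollary}

\begin{proof}
By hypothesis or by Lemma \ref{lem:fan}(ii), one of $Y,W$ has $|v|\le\pi/2+b$. By Lemma \ref{lem:fan}(i) and acuteness, the sign in \eqref{eq:fan} is $+$. Write $Y=Y_n$, so that $|v_n|\le\pi/2+2b<3\pi/2$. Since $t_n=y/x$ is in the fourth quadrant and $\sinh\ell$ is in the first, $\Re\cosh\tau_n>0$. Hence $|v_n|<\pi/2$.
\end{proof}

\subsection{Crossing an edge}
The next two lemmas hold for all Markoff maps. The first is standard \cite{Bow}.

\begin{Lemma}\label{lem:escape}
If $e=(X,Y;W\to Z)$ is escaping, then every edge beyond $e$, directed away from $e$, is escaping with strict inequalities. The regions beyond $e$ have modulus greater than $\max(|x|,|y|)$, and the moduli of the successive new regions along any ray tend to infinity.
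\end{Lemma}

\begin{proof}
We have $|z|\ge|xy|/2>\max(|x|,|y|)$, so $|xz-y|>|y|$ and $|yz-x|>|x|$. Now use induction.
\end{proof}

\begin{Lemma}\label{lem:step}
Let $e=(X,Y;W\to Z)$ be a separating edge with acute initial vertex and $|x|\le|y|$. Then $\Re(z/y)>0$. If $e$ is escaping, its terminal vertex is acute.
\end{Lemma}

\begin{proof}
Conjugating if necessary, let $\arg x=\alpha>0$, $\arg y=-\beta<0$ and $\arg w=\delta$. Then $\gamma=\arg(x^2+y^2)-\delta$ is congruent to $\arg z$ modulo $2\pi$, and $-2\beta<\arg(x^2+y^2)\le\alpha-\beta$. Hence
\[
-\pi/2<-\beta-\delta<\gamma+\beta\le\alpha-\delta<\pi/2.
\]
This proves the first statement and shows that $\gamma-\alpha<\pi/2$.

Suppose that $e$ is escaping and $\gamma-\alpha\le-\pi/2$. Put $\xi=\delta+\beta$ and $\eta=-\gamma-\beta$. Then $\alpha+\beta+\eta\ge\pi/2$ and $\xi-\eta=\arg(1+x^2/y^2)>0$, so $0<\eta<\xi<\pi/2$. The triangle with vertices $0$, $1$, $1+x^2/y^2$ has angle $\chi=\pi-2(\alpha+\beta)\le2\eta$ at $1$. By the law of sines,
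\[
\Big|\frac{zw}{y^2}\Big|=\frac{\sin\chi}{\sin(\chi+\xi-\eta)}\le\frac{\sin2\eta}{\sin(\xi+\eta)}.
\]
The law of sines applied to $x=w/y+z/y$ gives
\[
\Big|\frac wy\Big|=|x|\,\frac{\sin(\alpha+\eta)}{\sin(\xi+\eta)},\qquad\Big|\frac zy\Big|=|x|\,\frac{\sin(\xi-\alpha)}{\sin(\xi+\eta)}.
\]
As $|w|\le|z|$, we have $\alpha+\eta\le\xi-\alpha$. Therefore
\[
|x|^2\le\sin2\eta\,\big(\cot(\alpha+\eta)+\cot(\xi-\alpha)\big)<2\sin2\eta\cot\eta<4,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:path}(2)]
We start with an observation.

$(*)$ An edge which has no small side, is not on $\partial X_0$, and is directed away from $X_0$, is escaping.

\noindent Otherwise the reversed edge is escaping, and Lemma \ref{lem:escape} shows that $X_0$ is neither small nor of minimal modulus.

By Lemma \ref{lem:fan}(i) and (iii), after a sign change there is a separating edge $e_0\subset\partial X_0$ which has an acute endpoint and whose other side is central for $X_0$. We cross $e_0$ from that endpoint, and then follow separating edges away from $e_0$ in both directions. Let $e=(X,Y;W\to Z)$ be the edge about to be crossed. We prove by induction that if a side of $e$ is controlled then the other side is central for it, and that the terminal vertex of $e$ is acute.

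Let $X$ be a controlled side of $e$. If $e=e_0$, then either $X=X_0$, or both sides are small and Corollary \ref{cor:central} applies. If $X$ is also a side of the preceding edge, the corollary applies by induction. In the remaining case $X\ne X_0$ is small, and it is the new region at the head of the preceding edge $Y\cap W$. By Lemma \ref{lem:escape} that edge is not escaping. Since $X_0$ is small, $(*)$ shows that $Y$ or $W$ is small, so the corollary applies again.

To prove acuteness, name the sides so that $|x|\le|y|$, with $Y\ne X_0$ in case of equality. Lemma \ref{lem:step} gives $\Re(z/y)>0$. If $X$ is controlled, then $Y$ is central, so $\Re(z/x)>0$ by Lemma \ref{lem:fan}(i). If $X$ is not controlled, neither is $Y$. Then $e$ is escaping by $(*)$, and Lemma \ref{lem:step} applies.

The path never stops, because $\phi$ is generic. The last assertion follows from $(*)$ and \eqref{eq:leave}.
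\end{proof}

\section{Domain of discontinuity}\label{s:dom}

We first prove Theorem \ref{thmA}, which does not depend on \S\ref{s:est}. We then deduce Theorem \ref{thmB} from Theorem \ref{thm:path}.

\subsection{Maximality and non-emptiness}
Let $\mu$ be arbitrary, and let $x=\Lambda+\Lambda^{-1}\ne\pm2$ be the value at a region $X$ corresponding to the first coordinate. By \cite[\S3]{MPT}, the neighbors of $X$ have values
\begin{equation}\label{eq:mufan}
y_n=\mathfrak y+A\Lambda^{2n}+B\Lambda^{-2n},\qquad z_n=\mathfrak z-A\Lambda^{2n+1}-B\Lambda^{-2n-1}.
\end{equation}
Here $(\mathfrak y,\mathfrak z)$ is the center of the conic cut out by fixing $x$ in \eqref{eq:cubic}, and the equation of that conic is
\[
AB=\frac{P(x)}{(4-x^2)^2},\qquad P(x)=(px+s-x^2)(4-x^2)+q^2+r^2-qrx.
\]
The Dehn twist about $X$ shifts $n$ by one. Our use of these twists with Montel's theorem follows \cite{RR1}.

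\begin{proof}[Proof of Theorem \ref{thmA}]
(i) Suppose $\phi\notin\B_\mu$ has no value in $[-2,2]$. Then $\Omega_\phi(L)$ is infinite and connected, so infinitely many edges have both sides in it. By \eqref{eq:cubic}, the triples at their endpoints lie in a compact set $K$ depending only on $\mu$. Thus $g_n\phi\in K$ for infinitely many distinct $g_n\in\Gamma$.

If a measurable set $E$ has pairwise disjoint translates, then $\sum_g\vol(E\cap g^{-1}K)\le\vol K<\infty$. So almost every point of $E$ visits $K$ finitely often, and $E\setminus\B_\mu$ is null. This proves conservativity.

Now let $\phi$ lie in a domain of discontinuity, and let $U$ be a neighborhood of $\phi$ with $gU\cap U\ne\emptyset$ for only finitely many $g$. No map in $U$ has a value in $[-2,2]$. Otherwise, by the open mapping theorem, some map in $U$ has a value $\Lambda+\Lambda^{-1}\ne\pm2$ with $\Lambda$ a root of unity, and by \eqref{eq:mufan} it is fixed by a non-trivial power of a Dehn twist. So each coordinate of each $g\in\Gamma$ can be written on $U$ as $f+1/f$, with $f$ holomorphic and $|f|<1$. These functions $f$ are equicontinuous.

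If $\phi\notin\B_\mu$, it follows that the $g_n$ map a fixed neighborhood $V\subset U$ of $\phi$ into a compact set. The sets $g_nV$ have the same positive volume and overlap with bounded multiplicity. This is impossible.

(ii) If $\mu=(0,0,0,4)$, the values of $\phi$ are $-(u^jv^k+u^{-j}v^{-k})$, where $u,v\in\C^*$ and $(j,k)$ runs over the primitive vectors; see \cite[\S4]{RR2}. Either one value is in $[-2,2]$, or $j\log|u|+k\log|v|$ is bounded for infinitely many $(j,k)$. So $\B_\mu=\emptyset$, as is well known.

Suppose $\mu\ne(0,0,0,4)$. Since $P(\pm2)=(q\mp r)^2$, the monic quartic $P$ is not $(4-x^2)^2$. Hence $|AB|$ is unbounded for real $x$ with $2<|x|\le3$. For such $x$, write $AB=R^2\neq0$ and take $A=Re^{iv}$, $B=Re^{-iv}$. Then all the numbers $(y_n-\mathfrak y)/2R$ and $(z_n-\mathfrak z)/2R$ lie on the hyperbola $\{\pm\cosh(u+iv):u\in\R\}$.

The hyperbolas for $v=\pi/6,\pi/4,\pi/3$ are at mutual distance at least $2\kappa$, for some $\kappa>0$. So one of them is at distance at least $\kappa$ from both $-\mathfrak y/2R$ and $-\mathfrak z/2R$. With this $v$, every neighbor of $X$ has modulus at least $2\kappa|R|$. Choose $x$ so that this exceeds $k=\max(L,3)$. By connectedness $\Omega_\phi(k)=\{X\}$, and therefore $\phi\in\B_\mu$.
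\end{proof}

\subsection{Finite acute paths}
We return to $\Phi$. For an edge $(X,Y;W\to Z)$ of a directed acute path we now always take $\Im x>0$. We order the regions cyclically as $(X,Y,Z)$ at its terminal vertex and as $(Y,X,W)$ at its initial vertex. Consecutive edges give the same order at their common vertex.

The following criterion is a converse to the construction in \cite{Gu}. The role of real traces is familiar from the pleating varieties of Keen and Series \cite{KS}.

\begin{Proposition}\label{prop:core}
Suppose $\phi\in\Phi$ has a finite acute path with at least one edge, and that at each end the third region has a real value greater than $2$. Then the corresponding representation $\rho$ is discrete and faithful.
\end{Proposition}

\begin{proof}
We recall the standard dictionary; see \cite{Jo} and \cite[Chapter 2]{AWSY}. Regions correspond to ideal arcs on the punctured torus, and vertices to ideal triangulations. A vertex with $xyz\ne0$ gives a $\rho$-equivariant pleated plane in $\mathbb H^3$ with ideal vertices at the parabolic fixed points. Seen from a cusp, this plane is a periodic broken line with successive sides proportional to $x^2,y^2,z^2$, where the side $x^2$ joins the arcs $Y$ and $Z$, and so on.

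The pleated planes at the two ends of $(X,Y;W\to Z)$ differ by the orbit of an ideal tetrahedron, whose vertex link is the triangle $x^2+y^2=zw$. Along our path $0<\arg(x^2/y^2)<\pi$, so these tetrahedra are non-degenerate and have the same orientation. Their dihedral angles are
\[
\arg(zw)-2\arg y,\qquad2\arg x-\arg(zw),\qquad\pi-2(\arg x-\arg y),
\]
at the two edges $X$, the two edges $Y$, and the edges $Z$ and $W$, respectively.

Stack the tetrahedra in the order of the path. At a vertex with cyclic order $(X,Y,Z)$, the angle on the back side of the pleated surface along the arc $X$ is
\begin{equation}\label{eq:angle}
\pi-2(\arg y-\arg z)\in(0,2\pi),
\end{equation}
and similarly for $Y$ and $Z$. Comparing with the dihedral angles, we see that \eqref{eq:angle} equals the angle of the tetrahedron at which the arc appears. It increases by exactly the two angles of each further tetrahedron that keeps the arc, and the tetrahedron that removes the arc completes it to $2\pi$.

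Next we build a cap at the last vertex $(X,Y,Z)$, where $z=2\cosh\ell$ with $\ell>0$ real. The neighbors $X_n$ of $Z$, indexed so that $X_0=X$ and $X_{-1}=Y$, have values
\begin{equation}\label{eq:end}
x_n=2\coth\ell\,\cosh\tau_n,\qquad\tau_n=u_0+n\ell+iv,\qquad0<u_0<\ell,\quad0<v<\pi/2.
\end{equation}
The ranges of $u_0$ and $v$ come from the fact that $X\cap Y$ is separating. Cut along the arc $Z$, the pleated torus lifts to a strip of triangles, which we may take to be invariant under $\zeta\mapsto e^{2\ell}\zeta$. Its vertices form two orbits $p_j$ and $q_j$, and the arc $X_n$ lifts to the geodesics $p_jq_{j+n}$. The shapes of the tetrahedra around $Z$ give
\[
\frac{(q_n-p_0)(q_{n+1}-p_1)}{(p_1-p_0)(q_n-q_{n+1})}=\frac{x_n^2}{z^2}
\]
for all $n$. So after scaling $p_j=e^{2j\ell}$ and $q_j=-e^{2\tau_j}$. These points lie on two rays making an angle $\pi-2v$.

Let $H$ be their closed convex hull in $\mathbb H^3$. Its boundary consists of two vertical faces meeting along the axis $(0,\infty)$, and an invariant strip between the lines $p_jp_{j+1}$ and $q_jq_{j+1}$. After subdividing any quadrilateral faces, this strip is triangulated by the lifts of two consecutive arcs $X_{n-1},X_n$. Its bending angles are $2\arg x_n$ and $-2\arg x_{n-1}$, up to a common sign. By convexity they have the same sign, so $n=0$ by \eqref{eq:end}. Thus the strip is that of our last pleated surface. The back angles \eqref{eq:angle} at $X$ and $Y$ exceed $\pi$, so $H$ lies on the front side.

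The dihedral angle of $H$ along $p_0p_1$ is the angle at $q_0$ of the Euclidean triangle $p_0p_1q_0$. This angle is $\arg x-\arg y$, because $(q_0-p_0)/(q_0-p_1)=e^{-\ell}x/y$. The same holds along $q_0q_1$. So when we attach $H/\langle e^{2\ell}\rangle$ to the stack, it completes the back angles at $X$ and $Y$ to $2\pi$, and the total angle at $Z$ becomes $\pi$.

Attach a cap at the other end in the same way. We obtain a hyperbolic structure with holonomy $\rho$ on the product of the punctured torus with an interval. There is no shearing along edges, since all gluings are realized equivariantly in $\mathbb H^3$. The structure is complete, since the cusp holonomy is parabolic. Its boundary is totally geodesic except for convex bending along two closed geodesics. The developing map of a complete hyperbolic manifold with locally convex boundary is an embedding \cite[\S I.1.4]{CEG}, so $\rho$ is discrete and faithful.
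\end{proof}

\subsection{A monotone Hermitian form}
For a tangent vector $V$ to $\Phi$, write $\dot x$ for the derivative of $\log x$ along $V$. At a vertex of a directed acute path, with cyclic order $(X,Y,Z)$, define
\[
Q(V)=\Im\big(\dot x\,\overline{\dot y}+\dot y\,\overline{\dot z}+\dot z\,\overline{\dot x}\big)=\Im\big((\dot x-\dot z)\,\overline{(\dot y-\dot z)}\big).
\]
This form is indefinite, since $x/z$ and $y/z$ are local coordinates on $\Phi$. Reversing the path changes its sign. Differentiating $zw=x^2+y^2$, we find along each edge $(X,Y;W\to Z)$ that
\begin{equation}\label{eq:Q}
Q_{\rm terminal}-Q_{\rm initial}=\Im\big((\dot x-\dot y)\,\overline{(2\dot y-\dot z-\dot w)}\big)=2\,|\dot x-\dot y|^2\,\Im\frac{x^2}{x^2+y^2}.
\end{equation}
The last factor is positive. So $Q$ is non-decreasing along the path, and its increase over two consecutive edges is positive definite.

\begin{Proposition}\label{prop:qf}
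If $\phi$ is thick and the path of Theorem \ref{thm:path} meets only finitely many small regions, then $\phi\in\QF$.
\end{Proposition}

\begin{proof}
By \eqref{eq:leave} and Lemma \ref{lem:escape}, the path has a finite segment whose two extreme edges are escaping outwards, with strict inequalities. For all $\psi$ in a neighborhood $U$ of $\phi$, this segment is still an acute path with escaping extreme edges. By Lemmas \ref{lem:escape} and \ref{lem:step}, it extends in each direction to an acute path for $\psi$, which either is infinite or \emph{stops} at a region with a real value greater than $2$.

\emph{Claim.} Let $\Delta\subset U$ be a holomorphic disc through $\psi$, with tangent vector $V$ at $\psi$. If $Q(V)>0$ at some vertex of the path of $\psi$, then the forward path stops for some map in $\Delta$. If $Q(V)<0$ at some vertex, the same holds for the backward path.

By symmetry we treat the first case. If the forward path never stops on $\Delta$, then it is the same for all maps in $\Delta$, by connectedness. For each region along it, $\log x$ maps $\Delta$ into the strip $|\Im|<\pi/2$. Hence $|\dot x|\le K$ for a constant $K$. By \eqref{eq:leave} and Lemma \ref{lem:escape}, both $x$ and $y$ tend to infinity as the edge $(X,Y;W\to Z)$ moves forward. Since
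\[
z=\tfrac12xy\big(1+\sqrt{1-4x^{-2}-4y^{-2}}\big),
\]
we get $\dot z=\dot x+\dot y+o(1)$ and $Q=\Im(\dot y\,\overline{\dot x})+o(1)$.

Fix $k$. The region that appears $k$ steps later has logarithmic derivative $j\dot x+j'\dot y+o(1)$, where $j,j'$ are positive integers with $j+j'\ge k$. Multiplying by $\overline{\dot x}$ and by $\overline{\dot y}$ and taking imaginary parts gives $k|Q|\le2K^2+o(1)$. So $Q\to0$, contradicting \eqref{eq:Q}. This proves the claim.

Since $Q$ is indefinite, the claim shows that the forward path stops for a dense set of $\psi\in U$. For such a $\psi$, fix $\ell$ and vary $\tau_0$ in \eqref{eq:end}. This gives a small disc on which the forward path still stops. At the last vertex, its tangent vector satisfies
\[
Q=\Im\big(\tanh\tau_0\,\overline{\tanh\tau_{-1}}\big)<0,
\]
because $\tanh\tau_0$ is in the first quadrant and $\tanh\tau_{-1}$ is in the second. Applying the claim again, we see that both ends stop for a dense subset of $U$. By Proposition \ref{prop:core} and \eqref{eq:AH}, $U\subset\QF$.
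\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
A generic map in $\B$ is thick by Theorem \ref{thm:path}(1), and so it is quasi-Fuchsian by Proposition \ref{prop:qf}. Generic maps are dense in the open set $\B$. Hence $\B\subset\QF$ by \eqref{eq:AH}.
\end{proof}

\section{The complement of the domain}\label{s:erg}

To prove Theorem \ref{thmC}, we show that thick maps outside $\QF$ can be ignored, and then study the action near $(0,0,0)$.

\subsection{Thick maps}
We use \eqref{eq:Q} as an invariant cone field, in the manner of Wojtkowski \cite{Wo}.

\begin{Proposition}\label{prop:null}
Almost every thick map is quasi-Fuchsian.
\end{Proposition}

\begin{proof}
Let $E$ be the set of thick triples $(x,y,w)$ with $\Im x>0$ for which $X\cap Y$ lies on a bi-infinite acute path. Put $z=xy-w$. Advancing one step along the path replaces $(x,y,w)$ by $(z,y,x)$ or $(x,z,y)$, according to the sign of $\Im z$. This is a volume-preserving bijection of $E$. Let $E_0\subset E$ consist of the triples with at least two small entries. It is relatively compact in the smooth part of $\Phi$.

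If a thick map is not quasi-Fuchsian, its path meets infinitely many small regions, by Proposition \ref{prop:qf}. An edge leading to a new small region is not escaping. So, by Theorem \ref{thm:path}(2), infinitely many vertices of the path have two small regions. Suppose the proposition is false. Since $\vol E_0<\infty$, the set $E_1$ of points of $E_0$ that return to $E_0$ infinitely often in both directions then has positive measure. Let $f$ be the first return map on $E_1$, and $k$ the return time.

\emph{The return time is integrable.} By Lemma \ref{lem:escape}, every edge on the path of $\phi\in E_1$ has a small side. If $k(\phi)\ge2$, the $k$ edges up to the next return therefore lie on the boundary of a single small region $X$. Their other sides are central by Corollary \ref{cor:central}, so $(k-1)b<\pi$. Also $a\le b$, as $X$ is small. Hence $|x-2|=O(k^{-2})$. Since $dx\ne0$ along $\{x=2\}$, we get $\vol\{k\ge n\}=O(n^{-4})$.

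\emph{The exponents are non-zero.} Let $g_\phi$ be the polynomial automorphism of $\Phi$ given by the $k(\phi)$ steps from $\phi$ to $f\phi$, and let $g^n_\phi=g_{f^{n-1}\phi}\circ\dots\circ g_\phi$. The steps follow the linear recurrence around $X$. So $g_\phi$ and its inverse have $C^2$ norm $e^{O(k)}$ on balls of fixed radius about $\phi$ and $f\phi$, and the theorems of Oseledets and Pesin apply to these compositions \cite{BP}.

By \eqref{eq:Q} there is a measurable $c>0$ with $Q(Dg^2_\phi V)\ge(1+c(\phi))Q(V)$. By the ergodic theorem, at almost every $\phi$ all vectors with $Q(V)>0$ grow exponentially. As volume is preserved, the exponents are $\pm\lambda$ with $\lambda=\lambda(\phi)>0$, and these vectors are transverse to the stable direction.

\emph{An entire curve.} Let $\mathcal Z$ be the closed set of maps with $|\phi|\ge\sqrt2$ everywhere. It contains $E_1$ and is invariant under every $g_\phi$. By the theorems of Fubini and Lebesgue, almost every $\phi\in E_1$ is the center of a holomorphic disc $\zeta\mapsto\Delta(\zeta)$ such that $Q(\Delta'(0))>0$ and $0$ is a density point of $\Delta^{-1}(\mathcal Z)$. Put
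\[
r_n=\|Dg^n_\phi\,\Delta'(0)\|^{-1}\to0,\qquad h_n(\zeta)=g^n_\phi(\Delta(r_n\zeta)).
\]
For large $n$, the graph transform shows that $g^n_\phi(\Delta)$ contains a graph of small slope over the unstable axis of a holomorphic Pesin chart at $f^n\phi$. Apply Koebe's theorem to the inverse of $g^n_\phi\circ\Delta$ on this graph. It shows that $h_n$ stays within distance $1$ of $f^n\phi$ on a disc $|\zeta|<R(f^n\phi)$, where $R>0$ is measurable.

By recurrence, we can choose a subsequence of $n$ along which $f^n\phi$ stays in one Pesin set and, for each fixed $j$, both $k(f^{n-j}\phi)$ and $1/R(f^{n-j}\phi)$ are bounded. For each $j$ and large $n$ in this subsequence, $r_n/r_{n-j}\le Ce^{-\lambda j/2}$, with $C$ independent of $j$. The identity
\[
h_n(\zeta)=g^j_{f^{n-j}\phi}\big(h_{n-j}(\zeta r_n/r_{n-j})\big)
\]
now shows that these $h_n$ are locally bounded on $\C$. Any limit $h\colon\C\to\Phi$ has $\|h'(0)\|=1$. Its image lies in $\mathcal Z$, because $0$ is a density point. So the reciprocals of its coordinates are bounded entire functions, and $h$ is constant. This is a contradiction.
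\end{proof}

\subsection{A criterion for local ergodicity}
Call a point of $\Phi$ \emph{regular} if it has a neighborhood in which every $\Gamma$-invariant measurable set is null or conull. Work in a holomorphic chart in which $\omega$ is constant, and put
\[
g_{p,p',r}(\zeta)=\big(g(p+r\zeta)-p'\big)/r.
\]
Let $G=\SL\ltimes\C^2$, and let $N\subset G$ be the set of maps $\zeta\mapsto L\zeta+t$ with $\|L-I\|\le1$ and $|t|\le1$. Let $B_R\subset\C^2$ be the closed ball of radius $R$. We say that $P(p,r)$ holds if for every $A\in N$ there is $g\in\Gamma$ with $|g_{p,p,r}-A|<\eta$ on $B_{10}$. Since $N$ is compact, finitely many $g$ suffice, so this is an open condition.

The next proof uses commutators as in Ghys \cite{Gh} and in the Solovay--Kitaev algorithm \cite{DN}.

\begin{Lemma}\label{lem:SK}
There is a universal $\eta>0$ such that $P(p,r)$ implies that $p$ is regular.
\end{Lemma}

\begin{proof}
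All implied constants are universal. We first show that, under $P(p,r)$, each $A\in N$ has an approximation with
\begin{equation}\label{eq:refine}
g_{p,p,r}(\zeta)-A(\zeta)=O(\eta^{3/2}+\eta|\zeta|^2)\quad\text{on }B_4.
\end{equation}
Identify elements of $\Gamma$ with their rescalings. Take $g_0$ within $\eta$ of $A$, and let $J\in G$ be its $1$-jet at $0$. Then $J^{-1}A$ is within $O(\eta)$ of the identity. The Lie algebra of $G$ is perfect. So, up to an error $O(\eta^{3/2})$, the map $J^{-1}A$ is a product of boundedly many commutators of elements of $G$ within $O(\eta^{1/2})$ of the identity.

Replace these elements by $\eta$-approximations in $\Gamma$. By the Cauchy estimates, the commutator of holomorphic maps $\mathrm{id}+u$ and $\mathrm{id}+u'$ with $u,u'=O(\eta^{1/2})$ is $\mathrm{id}\pm[u,u']+O(\eta^{3/2})$ on a smaller ball. So the replacement changes each commutator by $O(\eta^{3/2})$. We obtain $h\in\Gamma$ with $h=J^{-1}A+O(\eta^{3/2})$ on $B_5$. As $g_0-J=O(\eta|\zeta|^2)$, the element $g=g_0h$ satisfies \eqref{eq:refine}.

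Replacing $r$ by $r/M$ multiplies the translation part of $A$ by $M$, and turns the error in \eqref{eq:refine} into $O(M\eta^{3/2}+\eta/M)$ on $B_{10}$. This is less than $\eta$ if we take $M$ large and then $\eta$ small. Hence $P(p,r)$ implies $P(p,r_k)$ for all $r_k=r/M^k$.

Now take a neighborhood of diameter less than $\eta r$ on which $P(\cdot,r)$ holds, and let $p,p'$ be any two of its points. We claim that for each $k$ there is $f\in\Gamma$ such that $F=f_{p,p',r_k}$ is within $\eta$ of the identity on $B_1$. For $k=0$ take $f=\mathrm{id}$. Given $F$, apply \eqref{eq:refine} at $(p',r_k)$ to the inverse of the $1$-jet of $F$. This gives $g\in\Gamma$ with $(gf)_{p,p',r_k}(\zeta)=\zeta+O(\eta^{3/2}+\eta|\zeta|^2)$. Rescaling as before proves the claim for $k+1$.

Thus, for every $k$, some element of $\Gamma$ maps $p+B_{r_k/2}$ into $p'+B_{r_k}$. Since volume is preserved, $p$ and $p'$ cannot be density points of an invariant set and of its complement, respectively.
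\end{proof}

\subsection{The action near the origin}
Let $\mathcal C=\{x^2+y^2+z^2=0\}\setminus\{0\}$. Let $\mathcal C^*\subset\mathcal C$ be the set where $x^2,y^2,z^2$ are not all real. Its complement has real codimension two, so $\mathcal C^*$ is connected.

\begin{Lemma}\label{lem:cone}
There is a connected open set $\mathcal O\subset\Phi$ of regular points with the following property. If $\phi_k\in\Phi$, $\eps_k\to0^+$, and $\phi_k/\eps_k$ converges to a point of $\mathcal C^*$, then $\phi_k\in\mathcal O$ for large $k$.
\end{Lemma}

\begin{proof}
For $x\ne0$ near $0$, parametrize $\Phi$ as in \eqref{eq:fan} by $y=xt_0$ and $z=xt_1$, now with $\ell=i\arccos(x/2)$ and $\tau_0=i\theta$, where $\theta\in\C/2\pi\Z$. Then $\omega=\pm d\ell\wedge d\tau_0$. The element of $\Gamma$ that shifts the neighbors of $X$ by four places acts, up to inversion, by
\begin{equation}\label{eq:twist}
\theta\mapsto\theta+4\arcsin(x/2).
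\end{equation}
As $\eps\to0$, the surfaces $\eps^{-1}\Phi$ converge to $\mathcal C$ away from the origin. The charts $(2\eps^{-1}\arcsin(x/2),\theta)$, in which $\omega$ is constant, converge to the chart $(x,\theta)$ of $\mathcal C$ given by $y=-ix\cos\theta$ and $z=ix\sin\theta$. For each real $t$, suitable powers of \eqref{eq:twist} converge locally uniformly to the rotation of $(y,z)$ through the angle $tx$. Up to a real factor, this is the Hamiltonian flow of $x^2$. The same holds for $y^2$ and $z^2$. So every element of the group $H$ generated by these three real flows is a limit of rescaled elements of $\Gamma$.

Let $\mathfrak h$ be the real Lie algebra generated by $x^2,y^2,z^2$ under the Poisson bracket. Put $\vartheta=2\theta$ and normalize the bracket by $\{x,\vartheta\}=1$. Then $\mathfrak h$ contains $x^2$ and $x^2\cos\vartheta$. Taking brackets with $x^2$ gives $x^{2j}\cos\vartheta$ and $x^{2j+1}\sin\vartheta$ for all $j\ge1$. Next,
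\begin{align*}
\{x^2,\{x^2\cos\vartheta,x^{2j}\cos\vartheta\}\}&=4(j-1)\,x^{2j+2}\cos2\vartheta,\\
\{x^2\cos\vartheta,x^{2j+1}\sin\vartheta\}&=\tfrac12x^{2j+2}\big(2j+3-(2j-1)\cos2\vartheta\big).
\end{align*}
Hence $\mathfrak h$ contains $x^6\big(P_0(x^2)+P_1(x^2)\cos\vartheta+xP_2(x^2)\sin\vartheta\big)$ for all real polynomials $P_0,P_1,P_2$. Real polynomials have arbitrary complex jets at a non-real point. So $\mathfrak h$ realizes every holomorphic $2$-jet at each point where $x^2\notin\R$, and by symmetry at each point of $\mathcal C^*$.

It follows that the three flows, lifted to the bundle of $\omega$-unimodular frames, are bracket generating over $\mathcal C^*$. By Chow's theorem $H$ is transitive on these frames, and the frames near a given one are reached by a smooth finite-dimensional family in $H$. Fix $p\in\mathcal C^*$ and a map $\zeta\mapsto L\zeta+t$ in $N$. For all small $r$ we then find $h\in H$ with $h(p)=p+rt$ and $Dh(p)=L$, whose second derivatives near $p$ are bounded independently of $r$. Doing this for a finite $\eta/2$-net in $N$, we see that $H$ has property $P(p,r)$ for some $r>0$.

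By openness, $\Gamma$ has this property at all points of $\eps^{-1}\Phi$ in a fixed neighborhood of $p$, for all small $\eps$. These points are regular by Lemma \ref{lem:SK}. Fix $p_0\in\mathcal C^*$. By continuity in $\eps$, the points so obtained near $\eps p_0$ lie in a single component $\mathcal O$ of the regular set. Joining $p$ to $p_0$ by a path in $\mathcal C^*$ and using compactness, we see that the points near $\eps p$ also lie in $\mathcal O$ when $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
An invariant measurable set is null or conull in $\mathcal O$. By Proposition \ref{prop:null}, ergodicity follows once we show that the orbit of every generic map $\phi$ that is not thick meets $\mathcal O$.

By Theorem \ref{thm:path}(1), there are $\phi_k\in\Gamma\phi$ with $\eps_k=\|\phi_k\|\to0$ and $\phi_k/\eps_k\to(x,y,z)\in\mathcal C$. If this limit is in $\mathcal C^*$, Lemma \ref{lem:cone} applies. Otherwise $x^2,y^2,z^2$ are real with sum zero, so one coordinate, say $x$, is real and non-zero. Let $s_k$ be the step of the twist \eqref{eq:twist} at $\phi_k$. It is not real, because $\phi$ is generic, while $s_k\to0$ and $\Im s_k/\Re s_k\to0$. So the subgroups $\Z s_k$ become dense in the cylinder $\C/2\pi\Z$ as $k\to\infty$. By applying suitable powers of the twist to $\phi_k$, we can make the limiting value of $\theta$ arbitrary. In particular we can move the limit into $\mathcal C^*$.

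Finally, generic maps in $\QF$ are thick, so $|\phi|\ge\sqrt2$ on the closure of $\QF$. By Theorem \ref{thm:path}(1), generic maps in $\partial\QF$ are thick. So $\partial\QF$ is null by Proposition \ref{prop:null}.
\end{proof}

The \emph{Fatou set} is the largest open set on which $\Gamma$ is a normal family, convergence to infinity being allowed.

\begin{Corollary}\label{cor:fatou}
The set $\Phi\setminus\QF$ is the closure of its interior, and almost every orbit in it is dense in it. The Fatou set of $\Gamma$ on $\Phi$ is $\QF$.
\end{Corollary}

\begin{proof}
Let $\mathcal U\subset\Phi\setminus\QF$ be the open set of maps with a value of modulus less than $\sqrt2$. An open set disjoint from $\mathcal U$ lies in the closure of $\QF$ by Proposition \ref{prop:null}, and hence in $\QF$ by \eqref{eq:AH}. So $\Phi\setminus\QF=\overline{\mathcal U}$, and ergodicity gives dense orbits.

The Fatou set contains $\QF$, and no map in it has a value in $[-2,2]$ \cite{RR1,RR2}. If it met $\mathcal U$, it would contain a point $\phi$ with $g_n\phi\to0$ for some $g_n\in\Gamma$. By the theorems of Montel and Hurwitz, $g_n\to0$ uniformly near $\phi$. This is impossible, since the $g_n$ preserve volume.
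\end{proof}

\section{Concluding remarks}\label{s:end}

Theorem \ref{thmA} holds for all boundary traces, but we have proved ergodicity on the complement of $\B_\mu$ only in the type-preserving case. For other $\mu$ we obtain only conservativity. Lemma \ref{lem:SK} applies to every $\mu$, and its hypothesis persists when $\mu$ is perturbed. What is missing is a substitute for Theorem \ref{thm:path}(2) and Proposition \ref{prop:null}, whose proofs rely on the homogeneous relation $zw=x^2+y^2$.

\end{document}
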